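\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\cL}{\mathcal L}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\sumplus}{\sideset{}{^+}\sum}

\title[Simultaneous non-vanishing of central $\mathrm{GL}_3$ $L$-values]{Simultaneous non-vanishing of central $\mathrm{GL}_3$ $L$-values under Dirichlet twists}
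\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that any two Hecke--Maass cusp forms for $\mathrm{SL}_3(\mathbb Z)$ have infinitely many common Dirichlet twists with non-zero central $L$-values. At least $Q^{1-\eps}$ such characters have conductor at most $Q$. We evaluate a mollified mixed moment of degree six, unconditionally and with no average along the critical line. The critical unbalanced range is treated by the dispersion method and a sieve applied through the functional equation.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Given several automorphic $L$-functions, one expects that a suitable Dirichlet twist makes all of their central values non-zero. The usual way to prove this is to average the product of the twisted values. The difficulty grows quickly with the total degree.

For one $L$-function of degree two, non-vanishing twists were found by Rohrlich \cite{Ro}. Luo \cite{Luo} settled degree three by averaging over factorable moduli, and Radziwi\l\l--Yang \cite{RY} reached degree four.

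For products of total degree at most four, see \cite{Za,BFM} for Dirichlet $L$-functions, \cite{DK} for degrees $(2,1)$, \cite{BFKMMS} for degrees $(2,2)$, and \cite{LLL,GM} for degrees $(3,1)$.

In total degree six, Conrey--Iwaniec--Soundararajan \cite{CIS6} evaluated the sixth moment of Dirichlet $L$-functions with a short average along the critical line. Chandee--Li--Matom\"aki--Radziwi\l\l\ \cite{CLMR} removed that average, and Chen--Lin \cite{CL} treated a variant with $\GL_2$ factors under Selberg's eigenvalue conjecture. Sharma \cite{Sh} recently proved simultaneous non-vanishing for degrees $(3,2,1)$ at level one. For two cuspidal factors of degree three, the mean value theorem of Conrey--Kwan--Lin--Turnage-Butterbaugh \cite{CKLT} requires an average along the critical line, so it gives no information at the central point.

We settle the simultaneous non-vanishing problem for two $\GL_3$ cusp forms of level one. The result is stated in \S\,\ref{ss:main} and the moment behind it in \S\,\ref{ss:moment}.

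\subsection{The family and the non-vanishing theorem}\label{ss:main}
Let $\pi_1\ne\pi_2$ be the cuspidal representations generated by two Hecke--Maass cusp forms for $\SL_3(\mathbb Z)$. Neither is assumed to be self-dual.

\begin{theorem}\label{thm:main}
For every $\eps>0$ and all sufficiently large $Q$, there are at least $Q^{1-\eps}$ even primitive Dirichlet characters $\chi$ of conductor at most $Q$ such that
\[
L(1/2,\pi_1\otimes\chi)L(1/2,\pi_2\otimes\chi)\ne0.
\]
\end{theorem}

Fix an integer $J\ge1$ and a small $\eta>0$. Put
\[
\theta:=\eta/100,\qquad z:=Q^{\theta/(3J)},
\]
and choose a prime $p\in[Q^{8\theta},2Q^{8\theta}]$. Fix a smooth non-zero function $\Psi\ge0$ supported in $(1,2)$. We use the average
\[
\Av F:=\frac1{\mathcal F}\sum_{p\mid q}\Psi\Big(\frac qQ\Big)\frac q{\varphi(q)}\sumplus_{\chi\bmod q}F(\chi),
\]
where $+$ indicates even primitive characters and $\mathcal F$ is defined by $\Av1=1$. Counting odd square-free moduli shows that $\mathcal F\asymp Q^2/p$.

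\subsection{The mollified mixed moment}\label{ss:moment}
Write $L(s,\pi_i)=\sum\lambda_i(n)n^{-s}$ and $1/L(s,\pi_i)=\sum\mu_i(n)n^{-s}$. With $I_j:=(z^{e^{-j}},z^{e^{1-j}}]$, define
\begin{equation}\label{eq:moll}
M_i(\chi):=\prod_{j\ge1}\ \sum_{\substack{\ell\mid n\Rightarrow\ell\in I_j\\ \Omega(n)\le Jj}}\frac{\mu_i(n)\chi(n)}{\sqrt n}.
\end{equation}
Here and below $\ell$ denotes a prime. Since $\sum je^{1-j}<3$, this polynomial has length at most $Q^\theta$. Set
\begin{gather*}
\mathcal M(Q):=\Av\Big[L(1/2,\pi_1\otimes\chi)M_1(\chi)\,\overline{L(1/2,\pi_2\otimes\chi)M_2(\chi)}\Big],\\
\mathfrak S(z):=L(1,\pi_1\times\widetilde\pi_2)\prod_{\ell\le z}L_\ell(1,\pi_1\times\widetilde\pi_2)^{-1}.
\end{gather*}

\begin{theorem}\label{thm:moment}
For fixed $J\ge1$ and fixed sufficiently small $\eta>0$, as $Q\to\infty$,
\[
\mathcal M(Q)=\mathfrak S(z)+O(2^{-J})+O_J(\eta^{1/4})+o(1),\qquad |\mathfrak S(z)|\asymp1.
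\]
The implied constants are independent of $\eta$, and depend on $J$ only where indicated.
\end{theorem}

\begin{remark}
We obtain neither an asymptotic formula for the moment without a mollifier nor a positive proportion in Theorem~\ref{thm:main}. The exponent $1-\eps$ comes from the large sieve bound for the fourth moment.
\end{remark}

\subsection{Difficulties at the central point}
Expand the two $L$-values as sums over $m\approx Q^u$ and $n\approx Q^v$, with $0\le u,v\le3$. Divisor switching treats $u,v<2$, and after two functional equations it treats $u,v>1$. Luo's method treats $|u-v|>1$. This leaves neighbourhoods of the points $(2,1)$ and $(1,2)$, where neither method saves anything; see \cite[\S\,2.3]{Sh}.

In \cite{CLMR,Sh}, this range is handled by opening one of the coefficient sequences as a Dirichlet convolution. Two cusp forms offer no such convolution.

\subsection{Outline of the proof}
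Away from the two critical points we follow known methods. Proposition~\ref{prop:switch} is a form of the asymptotic large sieve of \cite{CIS}, and Proposition~\ref{prop:root} is a form of Luo's estimate \cite{Luo}. Compare \cite[Propositions 3.1 and 3.2]{Sh}.

Near $(2,1)$, a sieve splits the longer sum into two parts. In the first part, $m$ has a prime factor in a prescribed interval. Linnik's dispersion method, in the style of \cite{BFI}, then gives a power saving. The extraction of a small prime factor is familiar from \cite{MR}, and it is combined with dispersion in \cite{RY}.

The second part has sparse coefficients. Its length exceeds $Q^2$, so the large sieve cannot exploit this. However, it is a Mellin integral of the $L$-function times a short polynomial. The functional equation shortens it to length about $Q$, and there we can compute its mean square.

The mollifier is of the type used in \cite{RS}. With it, the sieve only needs to save a constant factor, and all other estimates may lose small powers of $Q$.

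\subsection{Plan of this paper}
\S\,\ref{s:prelim} collects the tools. \S\,\ref{s:twisted} estimates two twisted moments, and \S\,\ref{s:tri} proves the dispersion estimate. Theorems~\ref{thm:moment} and~\ref{thm:main} are proved in \S\S\,\ref{s:moment} and~\ref{s:final}.

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$, $c_d(n)$ for the Ramanujan sum and $S(m,n;c)$ for the Kloosterman sum. A star restricts a sum to primitive characters or to reduced residues. For a finite sequence $\beta$, put $\widehat\beta(x)=\sum\beta_ne(nx)$. The numbers $\eps$ and $B$ are arbitrarily small and arbitrarily large. Implied constants may depend on the forms and the fixed smooth functions. In bounds that save a power of $Q$ or contain $Q^\eps$, they may also depend on $\eps,B,\eta,J$. Exponents written $O(1)$ are independent of $\eta$.

\section{Preliminaries}\label{s:prelim}

\subsection{$\GL_3$ $L$-functions}
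Let $\pi$ be one of $\pi_1,\pi_2,\widetilde\pi_1,\widetilde\pi_2$, with coefficients $\lambda_\pi(n)$. The Satake parameters $\alpha_{\pi,j}(\ell)$ are the roots of $x^3-\lambda_\pi(\ell)x^2+\overline{\lambda_\pi(\ell)}x-1$. Let $\rho_\pi$ be the completely multiplicative function with $\rho_\pi(\ell)=\max_j|\alpha_{\pi,j}(\ell)|$. Then
\[
1\le\rho_\pi(\ell)\le\min\{2+|\lambda_\pi(\ell)|,\ \ell^{5/14}\},
\]
where the last bound is due to Kim--Sarnak \cite{KS}. Also $\lambda_\pi(n),\mu_\pi(n)\ll\rho_\pi(n)n^\eps$. We abbreviate $\rho_i=\rho_{\pi_i}$.

By Rankin--Selberg theory \cite[Chapters 7 and 12]{Go}, $L(s,\pi\times\widetilde\pi)$ has a simple pole at $s=1$, while $L(s,\pi_1\times\widetilde\pi_2)$ is entire and polynomially bounded in vertical strips. Neither vanishes on $\Re s=1$ \cite{Sha}. The Wiener--Ikehara theorem gives
\begin{equation}\label{eq:pnt}
\sum_{\ell\le x}|\lambda_\pi(\ell)|^2\log\ell\sim x,\qquad \sum_{\ell\le x}\rho_\pi(\ell)^2\log\ell\ll x.
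\end{equation}
Here higher prime powers contribute $O(x^{6/7+\eps})$, because $\rho_\pi(\ell)^{2k}\le\ell^{5(k-1)/7}\rho_\pi(\ell)^2$. It follows that
\begin{equation}\label{eq:rho}
\sum_\ell\frac{\rho_\pi(\ell)^3}{\ell^{3/2}}<\infty,\qquad
\sum_\ell\frac{\rho_1(\ell)^2\rho_2(\ell)^2}{\ell^{9/5}}<\infty,\qquad
\sum_{n\le x}\frac{\rho_\pi(n)^2}n\ll x^\eps.
\end{equation}
In particular, the coefficients of $M_i$, including the factor $n^{-1/2}$, have absolute sum $O(Q^{\theta/2+\eps})$. By \eqref{eq:pnt} and \eqref{eq:rho},
\begin{equation}\label{eq:orth}
\Re\sum_{\ell\le z}\frac{\lambda_1(\ell)\overline{\lambda_2(\ell)}}\ell=\log\Big|L\Big(1+\frac1{\log z},\pi_1\times\widetilde\pi_2\Big)\Big|+O(1)=O(1).
\end{equation}
This proves $|\mathfrak S(z)|\asymp1$.

All Dirichlet twists of $L(s,\pi)$ are entire. For even primitive $\chi$ modulo $q$,
\begin{equation}\label{eq:fe}
L(1/2+s,\pi\otimes\chi)=\epsilon_\chi q^{-3s}\gamma_\pi(s)L(1/2-s,\widetilde\pi\otimes\overline\chi),\qquad \epsilon_\chi=\frac{\tau(\chi)^3}{q^{3/2}}.
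\end{equation}
The gamma quotient $\gamma_\pi$ is holomorphic for $\Re s<1/7$, has polynomial growth in vertical strips, and satisfies $|\gamma_\pi(0)|=1$. Finally, Miller \cite[Theorem 1.1]{Mi} proved that, uniformly in real $y$,
\begin{equation}\label{eq:miller}
\sum_{n\le x}\lambda_\pi(n)e(ny)\ll x^{3/4+\eps}.
\end{equation}

\subsection{Large sieve inequalities and exponential sums}
Reduced fractions whose denominators are at most $D$ and divisible by $t$ are $t/D^2$-spaced. Hence, for $\beta$ supported on $|n|\le N$, the large sieve \cite[Chapter 7]{IK} gives
\begin{equation}\label{eq:ls}
\sum_{\substack{d\le D\\t\mid d}}\frac d{\varphi(d)}\sumstar_{\chi\bmod d}\Big|\sum_n\beta_n\chi(n)\Big|^2
\le\sum_{\substack{d\le D\\t\mid d}}\ \sumstar_{a\bmod d}|\widehat\beta(a/d)|^2\ll\Big(\frac{D^2}t+N\Big)\|\beta\|_2^2.
\end{equation}
For $1/2\le\sigma\le1$ and $D,T\ge1$, the approximate functional equation and the hybrid large sieve \cite[Theorems 5.3 and 7.17]{IK} give
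\[
\sum_{d\le D}\ \sumstar_{\psi\bmod d}\int_{-T}^T|L(\sigma+it,\pi\otimes\psi)|^2\dd t\ll(DT)^{2+\eps}.
\]
Let $\psi^*$ denote the primitive character inducing $\psi$. Sorting by conductor, we obtain
\begin{equation}\label{eq:mean}
\sum_{r\le D}\frac1{\varphi(r)}\sum_{\psi\bmod r}\int_{\mathbb R}\frac{|L(\sigma+it,\pi\otimes\psi^*)|^2}{(1+|t|/T)^3}\dd t\ll(DT)^\eps DT^2.
\end{equation}

Let $\Kl_3(x)=p^{-1}\sum_{x_1x_2x_3\equiv x\,(p)}e((x_1+x_2+x_3)/p)$. Deligne's theorem gives
\begin{equation}\label{eq:deligne}
\Kl_3(u)\ll1,\qquad \sumstar_{x\bmod p}\Kl_3(ux)\overline{\Kl_3(u'x)}e(hx/p)\ll\sqrt p\qquad(p\nmid uu'h);
\end{equation}
see \cite{FKM}. Indeed, the sheaves attached to $\Kl_3(ux)e(hx/p)$ and $\Kl_3(u'x)$ are geometrically irreducible and have different slopes at infinity.

\begin{lemma}\label{lem:DI}
Let $(r,s)=1$, $j\ne0$ and $1\le N\le C^2$. Let $G$ be smooth, supported in a fixed compact subset of $(0,\infty)$, with $G^{(i)}\ll_i1$. Then
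\[
\sum_{0<|n|\le N}b_n\sum_{(c,r)=1}G\Big(\frac cC\Big)S(n\overline r,j;sc)\ll(rs|j|)^{O(1)}C^{1+\eps}\Big(\frac{C^2}N\Big)^{7/64}N^{1/2}\|b\|_2.
\]
\end{lemma}
\begin{proof}
Apply \cite[Theorem 9]{DI}, which combines Kuznetsov's formula for $\Gamma_0(rs)$ with the spectral large sieve, on each dyadic range of $n$. Bound the exceptional eigenvalues below by $1/4-(7/64)^2$ \cite{KS}.
\end{proof}

\subsection{Approximate functional equations}
A smooth weight $U$ on $(0,\infty)\times[Q,2Q]$ has \emph{length} $Z$ if
\[
(n\partial_n)^i(q\partial_q)^jU(n,q)\ll_{i,j}Q^\eps(1+n/Z)^{-B}\qquad(i,j\ge0).
\]
For $\chi$ modulo $q$, put $S(\pi,U;\chi):=\sum_n\lambda_\pi(n)\chi(n)n^{-1/2}U(n,q)$.

Fix a smooth $f$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1/10,\infty)$. For $1/2\le x\le5/2$, define
\[
f_x(n):=f\Big(\frac1\eta\Big(\frac{\log n}{\log Q}-x\Big)\Big).
\]
This weight has length $Q^{x+\eta/10}$. Its Mellin transform is $\widetilde f_x(s)=G_0(\eta s\log Q)Q^{xs}/s$, where
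\[
G_0(w):=-\int f'(u)e^{uw}\dd u\ll e^{\max(\Re w,0)/10}(1+|w|)^{-B},\qquad G_0(0)=1.
\]
Set
\[
A_i(x):=S(\pi_i,f_x;\chi),\qquad R_i(x):=L(1/2,\pi_i\otimes\chi)-A_i(x).
\]
A contour shift and \eqref{eq:fe} give $R_i(x)=\epsilon_\chi S(\widetilde\pi_i,V_{i,x};\overline\chi)$, where, for any $\sigma>0$,
\begin{equation}\label{eq:V}
V_{i,x}(n,q)=\frac1{2\pi i}\int_{(\sigma)}\gamma_{\pi_i}(-s)G_0(-\eta s\log Q)\Big(\frac{q^3}{nQ^x}\Big)^s\frac{\dd s}s.
\end{equation}
Taking $\sigma=1/\log Q$ and $\sigma=B$ shows that $V_{i,x}$ has length $Q^{3-x}$.

\subsection{The mollifier in the random model}
Given $q$, let $\X$ be the random completely multiplicative function for which $\X(\ell)=0$ if $\ell\mid q$, and the other $\X(\ell)$ are independent and uniform on the unit circle. Write $\E_q$ and $\|\cdot\|_r$ for the expectation and the $L^r$-norm. All estimates in this model are uniform for $q\le2Q$. For an interval $I$, put
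\[
\cL_{i,I}(s):=\prod_{\ell\in I}\prod_{j=1}^3\big(1-\alpha_{\pi_i,j}(\ell)\X(\ell)\ell^{-1/2-s}\big)^{-1}.
\]
We write $\cL_{i,z}$ if $I=(1,z]$, and $\cL_i$ if $I=(1,\infty)$. If $Y\ll1$ has mean zero, then
\begin{equation}\label{eq:local}
\E_q|1+Y|^4=1+O(\|Y\|_\infty^2),\qquad \E_qe^Y=1+\tfrac12\E_qY^2+O(\|Y\|_\infty^3).
\end{equation}

\begin{lemma}\label{lem:moll}
We have $\|M_i(\X)\cL_{i,z}(0)-1\|_4\ll2^{-J}$. For $\Re s\ge0$,
\[
\|M_i(\X)\cL_{i,z}(s)\|_2\ll(1+|s|\log z)^{O(1)}.
\]
\end{lemma}
\begin{proof}
Let $H_j(\zeta)$ be $\cL_{i,I_j}(0)^{-1}$ with each $\X(\ell)$ replaced by $\zeta\X(\ell)$. The $j$th factor $M_{i,j}$ of \eqref{eq:moll} is the Taylor polynomial of $H_j$ of degree $Jj$, evaluated at $1$. By Cauchy's formula,
\[
\|M_{i,j}\cL_{i,I_j}(0)-1\|_4\le2^{-Jj}\max_{|\zeta|=2}\|H_j(\zeta)\cL_{i,I_j}(0)\|_4\ll2^{-Jj}.
\]
The last step uses \eqref{eq:local} at each prime and $\sum_{\ell\in I_j}\rho_i(\ell)^2/\ell\ll1$. The factors are independent, so the first assertion follows by multiplying over $j$.

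The logarithm of the factor at $\ell$ in $\cL_{i,z}(s)/\cL_{i,z}(0)$ has mean zero and is $O(\rho_i(\ell)\ell^{-1/2}\min(1,|s|\log\ell))$. By \eqref{eq:local} and \eqref{eq:pnt}, this quotient has $L^4$-norm $\ll(1+|s|\log z)^{O(1)}$. H\"older's inequality finishes the proof.
\end{proof}

\section{Twisted moments}\label{s:twisted}

\subsection{Sums without a root number}

\begin{proposition}\label{prop:switch}
Let $\pi,\pi'\in\{\pi_1,\pi_2,\widetilde\pi_1,\widetilde\pi_2\}$, possibly equal. Let $U,U'$ have length $Z\in[1,Q^2]$, and let $1\le a,b\le Q$. Put
$F(\chi)=\chi(a)\overline\chi(b)S(\pi,U;\chi)\overline{S(\pi',U';\chi)}$. Then
\[
\Av F=\Av\E_qF(\X)+O\big(p^2(ab)^{3/2}Q^\eps(Z/Q^2)^{1/3}\big).
\]
\end{proposition}

\begin{proof}
Localize the two summation variables smoothly to $m\asymp N_1$ and $n\asymp N_2$. We may assume that $N_1,N_2\le ZQ^\eps$. Put $k=am$, $k'=bn$ and $K=\max(aN_1,bN_2)$. For $(kk',q)=1$,
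\[
\sumplus_{\chi\bmod q}\chi(k)\overline\chi(k')=\frac12\sum_\pm\sum_{\substack{cd=q\\ d\mid k\pm k'}}\mu(c)\varphi(d).
\]
The terms $k=k'$ give the main term. We bound the other terms before division by $\mathcal F$, splitting them at $c=C:=(Q^2/Z)^{1/3}$.

\emph{The terms with $c>C$.} Restoring the terms $k=k'$ costs $O(Q^{2+\eps}/C)$ by \eqref{eq:rho}. Detect the congruence by even characters $\psi$ modulo $d$, and apply Mellin inversion in $m$ and $n$. On the critical line, the Euler factors at primes dividing $cd$ contribute $O(Q^\eps)$. Thus \eqref{eq:mean}, with $T=1$, bounds the total by
\[
Q^\eps\sum_{c>C}(Q/c)^2\ll Q^{2+\eps}/C.
\]

\emph{The terms with $c\le C$.} Write $g=(k,k')$, $k=gk_1$ and $k'=gk_1'$. The conditions become $(kk',c)=1$, $(d,g)=1$, $p\mid cd$ and $d\mid k_1\pm k_1'$. We have
\[
\frac{cd\,\varphi(d)}{\varphi(cd)}=\frac{cd}{\varphi(c)}\sum_{j\mid(c,d)}\frac{\mu(j)}j.
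\]
By M\"obius inversion, this weight and the conditions $(d,g)=1$, $p\mid cd$ form a linear combination of the functions $d\,\mathbf 1_{r\mid d}$ with $r\le cgp$. The coefficients have absolute sum $O(Q^\eps)$.

Fix $c,g,r$ and switch to $h=|k_1\pm k_1'|/d$. The divisibility conditions become $rh\mid k_1\pm k_1'$, and $q$ is replaced by $c|am\pm bn|/(gh)$ in the smooth weights. The restriction $k\ne k'$ is now automatic, since $2c<Q$. As $(k_1,k_1')=1$, the congruence is detected by
\[
\frac1{\varphi(rh)}\sum_{\psi\bmod rh}\psi(\mp k_1)\overline\psi(k_1').
\]

Consider $h\asymp H$ and put $T=cK/(gHQ)$. The sum is empty unless $T\gg1$. After removing the factor $Q/c$, regard the smooth weight as a function of $\log(m/n)$ and $\log n$. Each derivative in the first variable costs $O(T)$, and each derivative in the second costs $O(1)$. The support in the first variable has measure $O(1/T)$. On $\Re s=\Re s'=\eps$, the double Mellin transform in $m,n$ is therefore
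\begin{equation}\label{eq:mellin}
\ll Q^\eps T^{-1}(1+|s|/T)^{-B}(1+|s+s'|)^{-B}.
\end{equation}
It multiplies the Euler product
\[
\sum_{\substack{(am,bn)=g\\(abmn,c)=1}}\frac{\lambda_\pi(m)\overline{\lambda_{\pi'}(n)}\psi(am/g)\overline\psi(bn/g)}{m^{1/2+s}n^{1/2+s'}}
=L(\tfrac12+s,\pi\otimes\psi^*)L(\tfrac12+s',\widetilde\pi'\otimes\overline{\psi^*})E(s,s').
\]
For $\Re s,\Re s'\ge\eps$ and $\ell\nmid abcgrh$, the factor of $E$ at $\ell$ is $1+O(\rho_\pi(\ell)\rho_{\pi'}(\ell)\ell^{-1-2\eps})$. At the other primes we take absolute values and use $g\mid am$, $g\mid bn$. Hence $E$ is holomorphic in this region and
\[
E(s,s')\ll Q^\eps(ab)^{1/2}\rho_\pi(g)\rho_{\pi'}(g)/g.
\]
By \eqref{eq:mellin} and \eqref{eq:mean}, the range $h\asymp H$ contributes
\[
\ll Q^\eps(ab)^{1/2}\frac{\rho_\pi(g)\rho_{\pi'}(g)}g\cdot\frac Qc\,rHT
\le Q^\eps(ab)^{1/2}\frac{\rho_\pi(g)\rho_{\pi'}(g)}g\,cpK.
\]
Summing over $H,r,g,c$ gives $O(p(ab)^{3/2}C^2ZQ^\eps)$. The choice of $C$ and $\mathcal F\asymp Q^2/p$ complete the proof.
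\end{proof}

\subsection{Sums with a root number}

\begin{proposition}\label{prop:root}
Let $X\le Q^2/p$, $|\nu(q)|\le1$ and $a,b\ge1$. For any complex numbers $\beta_n$,
\[
\Av\Big[\nu(q)\epsilon_\chi\chi(a)\overline\chi(b)\sum_{n\le X}\beta_n\overline\chi(n)\Big]\ll Q^\eps\Big(\Big(\frac{pX}{Q^2}\Big)^{1/2}+p^{-1/4}\Big)\|\beta\|_2.
\]
\end{proposition}

\begin{proof}
By Cauchy--Schwarz and \eqref{eq:ls}, the moduli divisible by $p^2$ contribute $O(p^{-1/2}\|\beta\|_2)$. We may thus suppose that $q=pr$, with $p\nmid r$, $r\le R:=2Q/p$ and $(ab,q)=1$. Define
\[
T_j(y;q):=\frac1{\sqrt q}\sumstar_{\chi\bmod q}\Big(\frac{\tau(\chi)}{\sqrt q}\Big)^j\overline\chi(y).
\]
For coprime moduli, $T_j(y;q_1q_2)=T_j(y\overline q_2^{\,j};q_1)T_j(y\overline q_1^{\,j};q_2)$. Orthogonality gives $\sum_{y\bmod q}|T_3(y;q)|^2\le q$. Evaluating a Gauss sum gives
\[
\sum_{y\bmod q}T_3(y;q)e(hy/q)=\mathbf 1_{(h,q)=1}\sqrt q\,T_2(-\overline h;q)\ll q^{1/2+\eps}.
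\]
The last bound is Weil's, applied to
\[
T_2(y;q)=q^{-3/2}\sum_{cd=q}\mu(c)\varphi(d)\sumstar_{\substack{w\bmod q\\ w\equiv y\,(d)}}S(1,w;q)\qquad((y,q)=1).
\]
Moreover, $T_3(y;p)=(1-1/p)\Kl_3(y)+p^{-2}$ for $p\nmid y$.

The sum over even $\chi$ produces $\frac12\sqrt q\sum_\pm T_3(\pm\overline abn;q)$. Fix the sign. By Cauchy--Schwarz in $n$, the square of the unnormalized sum is
\[
\ll Q^{1+\eps}\|\beta\|_2^2\sum_{r,r'}\Big|\sum_{n\in\mathbb Z}V(n/X)T_3(\pm\overline abn;pr)\overline{T_3(\pm\overline abn;pr')}\Big|,
\]
where $V\ge0$ is a smooth compactly supported majorant of $[0,1]$. Write $r=gs$ and $r'=g's'$, where $g,g'$ are the largest divisors composed of primes dividing $(r,r')$. Apply Poisson summation modulo $p[g,g']ss'$.

The zero frequency vanishes unless $r=r'$, because distinct primitive characters are orthogonal. For $r=r'$ it contributes $O(X)$. At a frequency $h\ne0$ the complete sum factors. The factors modulo $s$ and $s'$ give $O(Q^\eps\sqrt{ss'})$. The factor modulo $[g,g']$ is at most $[g,g']$ by Cauchy--Schwarz. The factor modulo $p$ is $O(\sqrt p)$ if $p\nmid h$, by \eqref{eq:deligne}, and is at most $p$ otherwise. The non-zero frequencies therefore contribute $O(Q^\eps\sqrt{pss'}\,[g,g'])$.

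The series $\sum[g,g'](gg')^{-3/2}$ over pairs with the same prime factors converges. Hence the sum over $r,r'$ is $O(RX+Q^\eps p^{1/2}R^3)$. Take the square root and divide by $\mathcal F\asymp QR$.
\end{proof}

\section{A trilinear estimate}\label{s:tri}

Put
\[
z_1:=Q^{\eta^{4/5}},\qquad z_2:=Q^{\eta^{1/10}},\qquad N:=Q^{1+2\eta}.
\]

\begin{proposition}\label{prop:tri}
Let $\eta$ be sufficiently small, $z_1\le P\le z_2$ and $Q^{2-2\eta}\le XP\le Q^{2+3\eta}$. Let $\alpha$ be supported on $[X,2X]$, $\xi$ on the primes in $[P,2P]$, and $\beta$ on $|n|\le N$. Suppose that
\[
\|\alpha\|_2,\ \|\xi\|_2,\ \|\beta\|_2\ll Q^\eps,\qquad \|\xi\|_\infty\ll P^{-1/7},\qquad \|\widehat\beta\|_\infty\ll Q^{1/4+\eta}.
\]
Then
\[
\Av\sum_{m,\ell,n}\alpha_m\xi_\ell\beta_n\chi(\ell m)\overline\chi(n)\ll Q^{-\eta}.
\]
\end{proposition}

The proof occupies this section. The hypotheses are invariant under $n\mapsto-n$, so we may sum over all primitive characters.

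\subsection{Reduction to Ramanujan sums}
For all integers $k,n$,
\begin{equation}\label{eq:kernel}
\frac q{\varphi(q)}\sumstar_{\chi\bmod q}\chi(k)\overline\chi(n)=\sum_{\substack{bd=q\\(b,d)=1}}\ \sum_{\substack{j^2\mid d\\ j\mid n}}\frac{\mu(b)\mu(j)}{\varphi(b)}c_b(k)c_b(n)c_d(k-n).
\end{equation}
Both sides are multiplicative in $q$. At $q=\ell$ both equal $c_\ell(k-n)-c_\ell(k)c_\ell(n)/(\ell-1)$. At a higher power of $\ell$ both equal $\mathbf 1_{\ell\nmid n}c_q(k-n)$.

Put $C=Q^{\eta^{9/10}}$ and let $\omega=\alpha*\xi$ be the Dirichlet convolution, so that $\|\omega\|_2\ll Q^\eps$. Open $c_d(k-n)$. By Cauchy--Schwarz, the terms with $bj>C$ contribute $O((\Sigma_1\Sigma_2)^{1/2})$ before division by $\mathcal F$, where
\[
\Sigma_1=\sum_{b,j,d}\ \sumstar_{a\bmod d}\frac1{\varphi(b)}\Big|\sum_k\omega_kc_b(k)e\Big(\frac{ak}d\Big)\Big|^2,\qquad
\Sigma_2=\sum_{b,j,d}\ \sumstar_{a\bmod d}\frac1{\varphi(b)}\Big|\sum_{j\mid n}\beta_nc_b(n)e\Big(\frac{an}d\Big)\Big|^2.
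\]
Here $bd\le2Q$, $(b,d)=1$, $j^2\mid d$ and $bj>C$. We may assume $\beta_0=0$, since $\chi(0)=0$.

The function $c_b(k)e(ak/d)$ is a sum of $\varphi(b)$ additive characters of exact denominator $bd$. Thus \eqref{eq:ls} gives $\Sigma_1\ll Q^{2+3\eta+\eps}$.

In $\Sigma_2$, write $c_b(n)=\sum_{u\mid(b,n)}u\mu(b/u)$ and $b=ub'$. Since $(u,d)=1$, we may apply \eqref{eq:ls} in the variable $n/u$. This gives
\[
\Sigma_2\ll Q^\eps\sum_n|\beta_n|^2\sum_{uj\mid n}\ \sum_{\substack{b'\le2Q\\ub'j>C}}\frac u{b'}\Big(\frac{Q^2}{(ub'j)^2}+\frac Nu\Big)\ll Q^\eps\Big(\frac{Q^2}C+N\Big).
\]
The terms with $bj>C$ therefore contribute $O(pQ^{2\eta}C^{-1/2})=O(Q^{-\eta})$ to the average.

Now fix $b,j$ with $bj\le C$. Since $\ell>C$, we have $c_b(\ell m)=c_b(m)$, which we absorb into $\alpha_m$. We absorb the periodic factor $c_b(n)\mathbf 1_{j\mid n}$ into $\beta_n$. This preserves the hypotheses up to factors $C^{O(1)}$. Remove $(b,d)=1$ by M\"obius inversion. We are left with $C^{O(1)}$ sums
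\[
\mathcal S=\sum_{m,\ell}\alpha_m\xi_\ell\mathcal K(\ell m),\qquad
\mathcal K(k)=\sum_n\beta_n\mathcal D(k-n),\qquad
\mathcal D(x)=\sum_{t\mid d}\Psi(d/D)c_d(x),
\]
with $Q/C\le D\le Q$ and $t\le C^3p$. For small $\eta$, the numbers $Q^{3\eta}$, $C$ and $t$ are at most $P$. It suffices to prove
\begin{equation}\label{eq:goal}
|\mathcal S|^2\ll Q^{4+4\eta}P^{-2/7}+P^{O(1)}Q^{4-1/8},
\end{equation}
because $pC^{O(1)}(Q^{2\eta}z_1^{-1/7}+z_2^{O(1)}Q^{-1/16})\ll Q^{-\eta}$ for small $\eta$.

\subsection{The diagonal terms}
Let $V\ge0$ be a smooth majorant of $[1,2]$ supported in $[1/2,3]$. Then
\[
|\mathcal S|^2\ll Q^\eps\sum_{\ell,\ell'}\xi_\ell\overline{\xi_{\ell'}}\sum_mV(m/X)\mathcal K(\ell m)\overline{\mathcal K(\ell'm)}.
\]
By \eqref{eq:ls} and its dual, the terms $\ell=\ell'$ contribute
\[
\ll Q^\eps P^{-2/7}\sum_{k\le6XP}|\mathcal K(k)|^2\ll Q^{2+3\eta+\eps}P^{-2/7}\sum_{d\le2Q}\ \sumstar_{a\bmod d}|\widehat\beta(a/d)|^2\ll Q^{4+4\eta}P^{-2/7}.
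\]

For $\ell\ne\ell'$, open the sums over $n,n'$ and put $\Delta=\ell'n-\ell n'$. The arguments $\ell m-n$ and $\ell'm-n'$ are non-zero, and $\mathcal D(x)\ll\sum_{d\le2Q}(d,x)\ll Q^{1+\eps}$ for these arguments. The divisor bound gives
\[
\sum_{\ell'n=\ell n'}|\xi_\ell\xi_{\ell'}\beta_n\beta_{n'}|\ll Q^\eps.
\]
Hence the terms $\Delta=0$ contribute $O(XQ^{2+\eps})=O(Q^{4+4\eta}/P)$.

Since $X\le Q^2$, it remains to show, for fixed $\ell\ne\ell'$, that
\begin{equation}\label{eq:off}
\sum_{\substack{n,n'\\\Delta\ne0}}\beta_n\overline{\beta_{n'}}\sum_mV(m/X)\mathcal D(\ell m-n)\mathcal D(\ell'm-n')\ll XP^{O(1)}Q^{2-1/8}.
\end{equation}
Put $\Gamma_\Delta=\sum_{\ell'n-\ell n'=\Delta}\beta_n\overline{\beta_{n'}}$, which is supported on $|\Delta|\le4PN$. Parseval's identity gives
\begin{equation}\label{eq:Gamma}
\|\Gamma\|_2\le\|\widehat\beta\|_\infty\|\beta\|_2\ll P^{O(1)}Q^{1/4},\qquad \|\Gamma\|_1\ll P^{O(1)}Q^{3/4}.
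\end{equation}
We apply Poisson summation to the periodic function of $m$ in \eqref{eq:off}.

\subsection{The zero frequency}
Put $d_0=d/(d,\ell)$. Considering the cases $\ell\nmid d$, $\ell\,\|\,d$ and $\ell^2\mid d$ shows that either $c_d(\ell m-n)$ vanishes for all $m$, or
\[
c_d(\ell m-n)=\kappa\,c_{d_0}(m-m_1),\qquad |\kappa|\le\ell,\qquad \ell m_1\equiv n\pmod{d_0},
\]
with $\kappa,m_1$ independent of $m$. The mean over $m$ of $c_{d_0}(m-m_1)c_{d_0'}(m-m_1')$ is $\mathbf 1_{d_0=d_0'}c_{d_0}(m_1-m_1')$. If $d_0=d_0'$, then $\ell\ell'(m_1-m_1')\equiv\Delta\pmod{d_0}$, so this mean has modulus at most $(d_0,\Delta)$.

For $\Delta\ne0$, the mean of $\mathcal D(\ell m-n)\mathcal D(\ell'm-n')$ is therefore $O(P^2Q^{1+\eps})$. It depends only on $\Delta$, since $\Delta$ determines $(n,n')$ up to multiples of $(\ell,\ell')$. By \eqref{eq:Gamma}, the zero frequency contributes $O(XP^{O(1)}Q^{7/4})$ to \eqref{eq:off}.

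\subsection{The non-zero frequencies}
Use $c_d(x)=\sum_{uv=d,\ v\mid x}\mu(u)v$ in both factors, with variables $u,v$ and $u',v'$. Put
\[
\delta=(\ell,v),\qquad\delta'=(\ell',v'),\qquad g=(v/\delta,v'/\delta'),
\]
and write $\ell=\delta\ell_1$, $v=\delta gv_1$, $\ell'=\delta'\ell_1'$, $v'=\delta'gv_1'$. For given $\delta,\delta',g$, these definitions amount to
\[
(g,\ell_1\ell_1')=1,\qquad(\ell_1'v_1,\ell_1v_1')=1.
\]
The congruences $\ell m\equiv n\pmod v$ and $\ell'm\equiv n'\pmod{v'}$ are soluble exactly when $\Delta_1:=\Delta/(\delta\delta'g)$ is an integer. They then define one class $m_0$ modulo $gv_1v_1'$. Write $\ell_1m_0=n/\delta+gv_1x$. The second congruence gives $\ell_1'v_1x\equiv-\Delta_1\pmod{\ell_1v_1'}$, whence
\begin{equation}\label{eq:phase}
\frac{m_0}{gv_1v_1'}\equiv-\frac{\Delta_1\overline{\ell_1'v_1}}{\ell_1v_1'}+\frac n{\ell gv_1v_1'}\pmod1.
\end{equation}
The frequency $h$ carries the phase $e(hm_0/(gv_1v_1'))$ and the weight
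\[
X\delta\delta'g\,\mu(u)\mu(u')\Psi\Big(\frac{uv}D\Big)\Psi\Big(\frac{u'v'}D\Big)\widehat V\Big(\frac{hX}{gv_1v_1'}\Big).
\]
We have $gv_1v_1'\le4Q^2/(uu'g)$ and $X\ge Q^2/P^2$. For $h\ne0$, the terms with $uu'g|h|>P^3$ are thus negligible. Fix one of the $P^{O(1)}$ remaining choices of $u,u',\delta,\delta',g,h$. Then $QP^{-O(1)}\le v_1,v_1'\le2Q$.

After multiplication by $h$, the last term of \eqref{eq:phase} is $O(P^{O(1)}/Q)$. Expand its exponential to first order. Since $\|\beta\|_1^2\ll P^{O(1)}Q$, the quadratic remainder contributes $O(XP^{O(1)}Q)$ trivially. We first treat the constant term of the expansion.

The conditions $t\mid uv$ and $t\mid u'v'$ say that $v_1=t_1w$ and $v_1'=t_1'w'$ for certain divisors $t_1,t_1'$ of $t$. Put $r=\ell_1't_1$ and $s=\ell_1t_1'$. We must bound
\[
\sum_{\Delta_1\ne0}\Gamma_{\delta\delta'g\Delta_1}\sum_{(rw,sw')=1}G\Big(\frac wW,\frac{w'}{W'}\Big)e\Big(-\frac{h\Delta_1\overline{rw}}{sw'}\Big),
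\]
where $QP^{-O(1)}\le W,W'\le Q$, and $G$ is supported in $[1,2]^2$ with bounded derivatives. Poisson summation in $w$ modulo $sw'$ produces the sums $S(-h\Delta_1\overline r,j;sw')$ with $|j|\le P^{O(1)}$, up to a negligible error. Their weights are $P^{O(1)}$ times smooth functions of $w'/W'$ with bounded derivatives.

For $j=0$ the Kloosterman sum has modulus at most $(h\Delta_1,sw')$. These terms give $O(P^{O(1)}Q\|\Gamma\|_1)=O(P^{O(1)}Q^{7/4})$. By Lemma~\ref{lem:DI} and \eqref{eq:Gamma}, the terms $j\ne0$ give
\[
\ll P^{O(1)}Q^{1+7/64+1/2}\|\Gamma\|_2\ll P^{O(1)}Q^{2-9/64}.
\]

The linear term of the expansion has the same shape, with $\beta_n$ replaced by $\beta_nn/N$ and an extra factor $P^{O(1)}/Q$. For it the trivial bound $\|\Gamma\|_2\le\|\beta\|_1\|\beta\|_2$ suffices. This proves \eqref{eq:off}, hence \eqref{eq:goal} and Proposition~\ref{prop:tri}.\qed

\section{The mollified mixed moment}\label{s:moment}

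Write $\langle F_1,F_2\rangle:=\Av[F_1M_1\overline{F_2M_2}]$.

\subsection{The diagonal terms}

\begin{lemma}\label{lem:diag}
For $x,y\in[1+\eta,2-\eta]$,
\[
\langle A_1(x),A_2(y)\rangle=\mathfrak S(z)+O(2^{-J})+o(1),\qquad
\langle R_1(x),R_2(y)\rangle=O(2^{-J})+o(1).
\]
\end{lemma}

\begin{proof}
All four weights have length at most $Q^{2-90\theta}$, and the root numbers cancel in the second expression. Expand the mollifiers and apply Proposition~\ref{prop:switch}, with $\overline\chi$ in place of $\chi$ in the second case. The total error is $O(p^2Q^{4\theta-30\theta+\eps})=o(1)$. We may therefore work in the random model for a fixed $q$.

The first expression becomes the integral of $\widetilde f_x(s)\widetilde f_y(s')$ against
\[
Z(s,s'):=\E_q\big[M_1\cL_1(s)\,\overline{M_2\cL_2(\overline{s'})}\big]
\]
on $\Re s=\Re s'=1/\log Q$. For mollifier indices $a,b$, the corresponding series is
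\[
\sum_{\substack{am=bn\\(abmn,q)=1}}\frac{\lambda_1(m)\overline{\lambda_2(n)}}{m^{1/2+s}n^{1/2+s'}}=L(1+s+s',\pi_1\times\widetilde\pi_2)E_{a,b}(s,s').
\]
For $\Re s,\Re s'\ge-1/20$ and $\ell\nmid abq$, the factor of $E_{a,b}$ at $\ell$ is $1+O(\rho_1(\ell)^2\rho_2(\ell)^2\ell^{-9/5})$. The other primes contribute $O(Q^\eps)$. By \eqref{eq:rho}, $Z$ is holomorphic there and is $O(Q^{\theta+\eps}(1+|s|+|s'|)^{O(1)})$.

Shift $s$, and then $s'$ in the residue, to real part $-1/20$. We obtain $Z(0,0)+o(1)$. Separating the primes up to $z$ from the others gives
\[
Z(0,0)=\E_q\big[M_1\cL_{1,z}(0)\,\overline{M_2\cL_{2,z}(0)}\big]\,\mathfrak S(z)(1+o(1)).
\]
We have used that only boundedly many primes above $z$ divide $q$. Lemma~\ref{lem:moll} proves the first assertion.

The same argument with \eqref{eq:V} bounds the second expression by
\[
\ll\big|\E_q\big[M_1\overline{\cL_{1,z}(0)}\ \overline{M_2}\cL_{2,z}(0)\big]\big|+o(1).
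\]
By Lemma~\ref{lem:moll}, this expectation differs by $O(2^{-J})$ from
\[
\E_q\Bigg[\frac{\overline{\cL_{1,z}(0)}}{\cL_{1,z}(0)}\,\frac{\cL_{2,z}(0)}{\overline{\cL_{2,z}(0)}}\Bigg]
=\prod_{\substack{\ell\le z\\ \ell\nmid q}}\Big(1-\frac{|\lambda_1(\ell)-\lambda_2(\ell)|^2}\ell+O\Big(\frac{\rho_1(\ell)^3+\rho_2(\ell)^3}{\ell^{3/2}}\Big)\Big),
\]
where we applied \eqref{eq:local}. By \eqref{eq:pnt} and \eqref{eq:orth},
\[
\sum_{\ell\le z}\frac{|\lambda_1(\ell)-\lambda_2(\ell)|^2}\ell\sim2\log\log z.
\]
Splitting at $(\log Q)^4$ shows that the primes dividing $q$ contribute $O(\log\log\log Q)$ to this sum. The product therefore tends to zero.
\end{proof}

\subsection{The cross terms}

\begin{lemma}\label{lem:cross}
If $x,y\in[1/2,5/2]$ and $x-y\ge1+\eta$, then $\langle R_1(x),A_2(y)\rangle=o(1)$.
\end{lemma}
\begin{proof}
Truncate the dual sum in $R_1(x)$ at $Q^{3-x+\eps}$. Separate its dependence on $q$ by \eqref{eq:V} with $\sigma=1/\log Q$. Its product with $\overline{A_2(y)}$ is a polynomial in $\overline\chi$ of length at most $Q^{2-90\theta+\eps}$, whose coefficients have $\ell^2$-norm $O(Q^\eps)$. Expand the mollifiers and apply Proposition~\ref{prop:root}. The result is
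\[
\ll Q^{\theta+\eps}\big(p^{1/2}Q^{-45\theta}+p^{-1/4}\big)\ll Q^{-\theta+\eps}.\qedhere
\]
\end{proof}

\subsection{The critical range}
Define
\[
B_1:=A_1(2+2\eta)-A_1(2-\eta),\qquad B_2:=A_2(1+\eta)-A_2(1-2\eta).
\]
Their weights have the entire Mellin transforms
\[
\Phi_1=\widetilde f_{2+2\eta}-\widetilde f_{2-\eta},\qquad\Phi_2=\widetilde f_{1+\eta}-\widetilde f_{1-2\eta}.
\]
Uniformly in $\eta$, for $|\Re w|\le1$,
\begin{equation}\label{eq:Phi}
\frac1{\log Q}\Phi_i\Big(\frac w{\log Q}\Big)\ll\eta(1+\eta|w|)^{-B}.
\end{equation}
With $k_0=\lfloor\eta^{-1/20}\rfloor$, introduce the sieve polynomial $\mathcal N$ by
\[
\mathcal P(s):=\sum_{z_1<\ell\le z_2}\frac{\lambda_1(\ell)\chi(\ell)}{\ell^{1/2+s}},\qquad
\mathcal N(s):=\sum_{k=0}^{k_0}\frac{(-\mathcal P(s))^k}{k!}.
\]
It has length at most $Y:=Q^{\eta^{1/20}}$. Split $B_1=B^\flat+B^\sharp$, where
\[
B^\flat:=\frac1{2\pi i}\int_{(1)}L(1/2+s,\pi_1\otimes\chi)\mathcal N(s)\Phi_1(s)\dd s.
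\]

\begin{lemma}\label{lem:sharp}
We have $\langle B^\sharp,B_2\rangle=o(1)$.
\end{lemma}
\begin{proof}
Since $1-\mathcal N$ is $\mathcal P$ times a polynomial in $\mathcal P$,
\[
B^\sharp=\sum_{z_1<\ell\le z_2}\sum_m\frac{\lambda_1(\ell)a(m)\chi(\ell m)}{\sqrt{\ell m}}(f_{2+2\eta}-f_{2-\eta})(\ell m),\qquad a(m)\ll\rho_1(m)m^\eps.
\]
Split $\ell$ and $m$ dyadically, retaining the boxes that meet the support of the weight. Separate the variables by Mellin inversion on $\Re s=0$, which costs $O(1)$ by \eqref{eq:Phi}. Multiply the $m$-sum by $M_1$ and split it dyadically again. This gives sequences $\alpha,\xi$ as in Proposition~\ref{prop:tri}, by \eqref{eq:rho} and $\lambda_1(\ell)\ell^{-1/2}\ll\ell^{-1/7}$.

Write $\overline{M_2B_2}=\sum\beta_n\overline\chi(n)$. Then $\beta$ is supported on $n\le Q^{1+2\eta}$ and $\|\beta\|_2\ll Q^\eps$. Applying \eqref{eq:miller} and partial summation for each mollifier index gives
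\[
\|\widehat\beta\|_\infty\ll Q^{\theta/2+\eps}Q^{(1+2\eta)/4}\ll Q^{1/4+\eta}.
\]
Proposition~\ref{prop:tri} now applies to each of the $O(\log^3Q)$ pieces.
\end{proof}

\begin{lemma}\label{lem:flat}
For all sufficiently large $Q$,
\[
\Av|M_2B_2|^2\ll_J\log(1/\eta),\qquad \Av|M_1B^\flat|^2\ll_J\eta^{3/5}.
\]
\end{lemma}

\begin{proof}
We first pass to the random model. For $B_2$ this is immediate from Proposition~\ref{prop:switch}. For $B^\flat$, move the contour to $\Re s=-1$ and use \eqref{eq:fe}. There is no residue, and
\begin{equation}\label{eq:flatdual}
B^\flat=\frac{\epsilon_\chi}{2\pi i}\int_{(1)}L(1/2+s,\widetilde\pi_1\otimes\overline\chi)\mathcal N(-s)\gamma_{\pi_1}(-s)q^{3s}\Phi_1(-s)\dd s.
\end{equation}
Expanding $\mathcal N$ expresses $\overline{\epsilon_\chi}B^\flat$ as a combination, with coefficients $O(Q^\eps)$, of the sums $\chi(a)S(\widetilde\pi_1,U_a;\overline\chi)$ for $a\le Y$. Each $U_a$ has length at most $YQ^{1+\eta}$. Hence Proposition~\ref{prop:switch} replaces $\Av|M_1B^\flat|^2$ by the random model of \eqref{eq:flatdual}, with error $O(Y^{O(1)}Q^{-1/3})=o(1)$.

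In the random model, take both Mellin integrals on the line with real part $1/\log Q$. Write $s=w/\log Q$, $s'=w'/\log Q$ and $\tau=\Im(w-w')$. We must integrate the covariances
\begin{align*}
\mathcal C_2&=\E_q\big[|M_2|^2\cL_2(s)\overline{\cL_2(s')}\big],\\
\mathcal C_1&=\E_q\big[|M_1|^2\,\overline{\cL_1(\overline s)}\mathcal N(-s)\,\cL_1(\overline{s'})\overline{\mathcal N(-s')}\big]
\end{align*}
against a measure which, by \eqref{eq:Phi}, is
\begin{equation}\label{eq:measure}
\ll\eta^2(1+\eta|w|)^{-B}(1+\eta|w'|)^{-B}|\mathrm dw|\,|\mathrm dw'|.
\end{equation}
By independence, the covariances factor over ranges of primes. By Lemma~\ref{lem:moll}, the primes up to $z$ contribute $O\big(((1+\eta|w|)(1+\eta|w'|))^{O(1)}\big)$, which is absorbed in \eqref{eq:measure}.

The factors from primes above $z$ are $O_{\eta,J}(1)$, uniformly in $w,w',q,Q$. By dominated convergence, it suffices to bound them in the limit $Q\to\infty$ with $w,w'$ fixed. The boundedly many primes above $z$ that divide $q$ do not affect this limit. By \eqref{eq:pnt},
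\begin{equation}\label{eq:limit}
\sum_{Q^a<\ell\le Q^b}\frac{|\lambda_i(\ell)|^2}{\ell^{1+\zeta/\log Q}}\longrightarrow\int_a^be^{-\zeta u}\frac{\dd u}u
\end{equation}
for fixed $0<a<b\le\infty$ and $\zeta\in\mathbb C$, where $\Re\zeta>0$ if $b=\infty$. If $\mathcal N$ involves no prime of $(Q^a,Q^b]$, then the factor from this range has limiting modulus
\begin{equation}\label{eq:plain}
\exp\Big(\int_a^be^{-2u}\cos(\tau u)\frac{\dd u}u\Big)\ll\min\Big\{\frac ba,\ 1+\frac1{a(1+|\tau|)}\Big\}.
\end{equation}
For $\mathcal C_2$, take $a=\theta/(3J)$ and $b=\infty$. Integration against \eqref{eq:measure} gives the first assertion.

For $\mathcal C_1$, \eqref{eq:plain} bounds the factors from $(z,z_1]$ and $(z_2,\infty)$ by $O_J(\eta^{-1/5})$ and $O(\eta^{-1/10})$. It remains to consider $I=(z_1,z_2]$. We have $\sum_{\ell\in I}\rho_1(\ell)^2/\ell\ll\log(1/\eta)$. Cauchy's formula and \eqref{eq:local} give
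\[
\|\mathcal N(-s)-e^{-\mathcal P(-s)}\|_4\le2^{-k_0}\max_{|\zeta|=2}\|e^{-\zeta\mathcal P(-s)}\|_4\ll2^{-k_0}\eta^{-O(1)}.
\]
Likewise $\cL_{1,I}(\overline s)$ and $e^{-\mathcal P(-s)}$ have $L^4$-norm $O(\eta^{-O(1)})$. We may thus replace both copies of $\mathcal N$ by $e^{-\mathcal P}$, at a cost of $O(\eta^2)$.

After this replacement the expectation is an Euler product. The logarithm of the random factor at $\ell$ has mean zero and linear part
\[
\frac{\lambda_1(\ell)\X(\ell)}{\sqrt\ell}\big(\ell^{-\overline{s'}}-\ell^{s}\big)+\frac{\overline{\lambda_1(\ell)\X(\ell)}}{\sqrt\ell}\big(\ell^{-s}-\ell^{\overline{s'}}\big).
\]
By \eqref{eq:local}, its exponential has expectation
\[
1+\frac{|\lambda_1(\ell)|^2}\ell\big(\ell^{s+\overline{s'}}+\ell^{-s-\overline{s'}}-2\big)+O\Big(\frac{\rho_1(\ell)^3}{\ell^{3/2}}\Big).
\]
By \eqref{eq:limit}, the product over $I$ has limiting modulus
\[
\exp\Big(2\int_{\eta^{4/5}}^{\eta^{1/10}}\big(\cosh(2u)\cos(\tau u)-1\big)\frac{\dd u}u\Big)\ll(1+\eta^{1/10}|\tau|)^{-2}+\eta^{7/5}.
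\]
The integral of this bound against \eqref{eq:measure} is $O(\eta^{9/10})$. Including the other two ranges gives $O_J(\eta^{9/10-1/5-1/10})=O_J(\eta^{3/5})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:moment}}
Write $L_i=L(1/2,\pi_i\otimes\chi)$ and $x=2-\eta$. Then
\[
\mathcal M(Q)=\langle A_1(x),A_2(x)\rangle-\langle R_1(x),R_2(x)\rangle+\langle R_1(x),L_2\rangle+\langle L_1,R_2(x)\rangle.
\]
By Lemma~\ref{lem:diag}, the first two terms give $\mathfrak S(z)+O(2^{-J})+o(1)$. Since $B_1=R_1(x)-R_1(2+2\eta)$, the third term is
\[
\langle R_1(x),R_2(1+\eta)\rangle+\langle R_1(2+2\eta),A_2(1+\eta)\rangle+\langle B_1,A_2(1-2\eta)\rangle+\langle B_1,B_2\rangle.
\]
The first of these is $O(2^{-J})+o(1)$ by Lemma~\ref{lem:diag}. The next two are $o(1)$ by Lemma~\ref{lem:cross}. Lemmas~\ref{lem:sharp} and~\ref{lem:flat}, with Cauchy--Schwarz, give
\[
\langle B_1,B_2\rangle\ll_J\eta^{3/10}(\log(1/\eta))^{1/2}+o(1)\ll_J\eta^{1/4}+o(1).
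\]
The term $\langle L_1,R_2(x)\rangle$ is treated by conjugating and interchanging $\pi_1$ and $\pi_2$. The bounds for $\mathfrak S(z)$ were proved in \eqref{eq:orth}.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{s:final}

Choose $J$ large, and then $\eta$ small in terms of $J$. Theorem~\ref{thm:moment} gives $|\mathcal M(Q)|\gg1$ for all large $Q$.

Write $L_i=A_i(3/2)+R_i(3/2)$. Truncate the dual sum and separate its dependence on $q$ by \eqref{eq:V}. Applying \eqref{eq:ls} to the squares of the two sums gives
\[
\Av|L_i|^4\ll\frac p{Q^2}\,Q^{3+\eta/5+\eps}=pQ^{1+20\theta+\eps}.
\]
The same bound holds for $\Av|L_1L_2|^2$.

Let $\mathcal R$ be the number of even primitive characters of conductor at most $2Q$ with $L_1L_2\ne0$. Since $M_1M_2\ll Q^{\theta+\eps}$, the Cauchy--Schwarz inequality yields
\[
1\ll|\mathcal M(Q)|^2\ll Q^{2\theta+\eps}\cdot\frac{p\mathcal R}{Q^2}\cdot pQ^{1+20\theta}\ll\mathcal R\,Q^{-1+38\theta+\eps}.
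\]
Hence $\mathcal R\ge(2Q)^{1-\eta}$ for large $Q$. As $\eta$ may be taken arbitrarily small, the theorem follows.\qed

\end{document}
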